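# Dynamic (2k−1)-Spanners against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$, we maintain a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges of a fully dynamic graph, against an adaptive adversary, in $\tilde O(n^{1/k})$ worst-case update time. This stretch–size trade-off was previously known with sublinear update time only for $k=2$. We also obtain polylogarithmic worst-case update time with the same size and stretch $O(k\log\log n)$. Both algorithms tolerate an adversary that sees all past random bits.

## 1. Introduction

A subgraph $H\subseteq G$ is an *$\alpha$-spanner* if the endpoints of every edge of $G$ are at distance at most $\alpha$ in $H$. Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges [1]. This is optimal under Erdős's girth conjecture.

Against an oblivious adversary, essentially this trade-off can be maintained under edge insertions and deletions in polylogarithmic amortized time [3, 12]. Whether it can be maintained quickly against an adaptive adversary is left open in [7]. Beimel et al. [5, Open Question 4.8] ask specifically for polylogarithmic update time.

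The best previous adaptive results, to our knowledge, are listed below. W means worst-case and A means amortized.

| Source | Stretch | Size | Update time |
|---|---|---|---|
| Ausiello, Franciosa, Italiano [2] | $5$ | $O(n^{4/3})$ | $O(n)$, A |
| Bhattacharya, Saranurak, Sukprasert [7] | $3$ | $O(n^{3/2})$ | $\tilde O(\sqrt n)$, W |
| Same [7] | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\mathrm{poly}(n)$, W |
| Bernstein et al. [6], de-amortized in [15] | $\mathrm{polylog}\,n$ | $\tilde O(n)$ | $\tilde O(1)$, W |
| Kyng, Meierhans, Zöcklein [14] | $\omega(1)$ | $n^{1+o(1)}$ | $n^{o(1)}$, A |
| Chuzhoy, Parter [9] | $\mathrm{poly}(k)\,2^{O(1/\delta^6)}$ | $n^{1+O(1/k)}$ | $n^{O(\delta)}$, W |
| **Theorem 1** | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{1/k})$, W |
| **Theorem 2** | $O(k\log(1/\delta))$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{\delta})$, W |

The result of [9] requires $512\le k\le(\log n)^{1/49}$ and $1/k\le\delta\le1/400$. It is deterministic, as are the listed algorithms of [2, 7]. Ours are randomized.

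### Results

Graphs are simple and unweighted. The notation $\tilde O$ hides an absolute power of $\log n$, independent of $k$ and $\delta$. We use a word RAM that can draw uniform integers from polynomial ranges. The adversary is computationally unbounded and sees all past random choices.

Our algorithms preprocess an $m$-edge graph in $\tilde O(n+m)$ time and maintain $H\subseteq G$ explicitly. The time and size bounds always hold. For any chosen constant $c$ and every $t$, the stretch bound holds after update $t$ with probability at least $1-n^{-c}$.

**Theorem 1.** For every integer $k\ge2$, a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges can be maintained under adaptive insertions and deletions in $\tilde O(n^{1/k})$ worst-case update time.

**Theorem 2.** For every integer $k\ge2$ and every $\delta\in[1/\log_2 n,1/2]$, an $O(k\log(1/\delta))$-spanner with $\tilde O(n^{1+1/k})$ edges can be maintained in the same model in $\tilde O(n^\delta)$ worst-case update time. In particular, stretch $O(k\log\log n)$ is achievable in polylogarithmic time.

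Theorem 1 shows that the optimal trade-off can be maintained adaptively in sublinear time for every $k$. It answers the question of Beimel et al. as posed when $k=\Omega(\log n/\log\log n)$, giving the first sublogarithmic stretch with near-linear size and polylogarithmic time.

Theorem 2 answers their question for all $k$ up to an $O(\log\log n)$ factor in the stretch. We do not obtain stretch exactly $2k-1$ in polylogarithmic time for small $k$. That case remains open.

### Approach and credits

We build on the *temporal aggregation* principle of Haeupler and Paramonov [13]. They make the current state a splice of static random objects drawn at a few landmark times. They analyze it through a *table game*, in which the adversary selects entries from a table of samples. This gives upper bounds on subadditive loads. A spanner instead needs a lower bound: a short path must survive in the splice.

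Our proof has three steps.

1. We give each edge a static *score*, measuring the overlap of branching random walks from its endpoints. Many edges have high score, and we find them in near-linear time (§3).
2. Each vertex keeps random incident edges. A table-game argument shows that high overlap survives every splice of these samples. Each deletion starts two short random walks. The visited vertices refresh their samples and give up responsibility for a few edges (§4).
3. Those edges are certified again at landmark times. At any moment, the certificates in use come from $O(\log n)$ landmarks (§6).

Refreshing a vertex's sample comes from [6]. Pre-drawn samples and refreshes triggered through random neighbors also appear in the recent spectral sparsifier of [17]. Our branching process is the coalescing-branching walk of [11], and our score estimator follows [4, 10]. The schedule behind Theorem 2 is inspired by Seymour's region growing [18]. Background rebuilding is classical [16].

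## 2. Parameters and tail bounds

Assume that $n$ is large and $k\le\log_2 n$. For larger $k$, run the algorithm with $\lfloor\log_2n\rfloor$.

The construction has two integer parameters, chosen in §5: a depth $r\ge2$ with $r=O(\log^2n)$, and a work parameter $\Delta\ge2$. It will achieve stretch $2r-1$ and update time $\tilde O(\Delta)$. For a large constant $C_0$, put

$$
\varepsilon=\frac1{8r},\qquad \gamma=\max\{r,\lceil C_0\ln n\rceil\},\qquad L=2400r^3\gamma^2,\qquad \eta=\frac{24r\gamma^2}{L}=\frac1{100r^2}.
$$

A probability is *negligible* if it is at most $n^{O(1)}e^{-\gamma}$, with an absolute exponent. Taking $C_0$ large makes it at most $n^{-c}$. Every auxiliary graph will have at most $n^2$ vertices and at most $n^2$ edges.

A *profile* is a sequence $D_1,\dots,D_r$ of positive multiples of $\Delta$. Given a profile, write

$$
W_0=1,\qquad W_i=D_1\cdots D_i,\qquad D=\max_iD_i,\qquad K=LD.
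$$

For Theorem 1, every $D_i$ equals $\Delta\approx n^{1/k}$.

We use two standard inequalities.

**Chernoff bound.** If $Z$ is a sum of independent variables in $[0,M]$ and $0<\lambda\le1$, then with probability at least $1-e^{-\gamma}$,

$$
Z\le(1+\lambda)\mathbb EZ+M\gamma/\lambda. \tag{1}
$$

In particular, a sum of independent indicators with mean at most $1$ is at most $2\gamma$ with this probability.

**Self-bounding functions** [8, Theorem 6.12]. Let $Z\ge0$ be a function of independent variables $Y_p$. Suppose there are functions $Z_p$, not depending on $Y_p$, such that $0\le Z-Z_p\le M$ and $\sum_p(Z-Z_p)\le Z$. Then $\Pr[Z\le\mathbb EZ-t]\le\exp(-t^2/(2M\,\mathbb EZ))$ for $t>0$. By AM–GM, for any $g>0$, with probability at least $1-e^{-g}$,

$$
Z\ge(1-\varepsilon)\mathbb EZ-\frac{Mg}{2\varepsilon}. \tag{2}
$$

## 3. Scores

Fix a profile and a static graph $X$ with minimum degree at least $K$. Write $d(x)$ for the degree of $x$ in $X$.

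For each *layer* $i\in\{1,\dots,r\}$ and vertex $x$, let $B_i(x)$ consist of $D_i$ uniform neighbors of $x$. All samples are independent. Define

$$
R_0(x)=\{x\},\qquad R_i(x)=\bigcup_{y\in B_i(x)}R_{i-1}(y),\qquad R_i(S)=\bigcup_{x\in S}R_i(x).
$$

Always $|R_i(x)|\le W_i$. An *arc* is an edge with an orientation. The *score* of an arc $(u,v)$ at depth $j\in\{1,\dots,r\}$ is

$$
\sigma_j(u,v)=\frac{\mathbb E\,|R_j(u)\cap R_{j-1}(v)|}{W_{j-1}}\in[0,1].
$$

**Lemma 3.** If $W_r\ge2|V(X)|$, then for some $j$ at least a $2\varepsilon$ fraction of the arcs have $\sigma_j\ge2\varepsilon$.

*Proof.* Let $v_1,\dots,v_{D_j}$ be the samples in $B_j(u)$, and let $U_s=\bigcup_{s'<s}R_{j-1}(v_{s'})$. Then

$$
|R_j(u)|=\sum_s\bigl(|R_{j-1}(v_s)|-|R_{j-1}(v_s)\cap U_s|\bigr).
$$

The sample $v_s$ is independent of the earlier samples and the lower layers. So the expectation of term $s$ is the average, over neighbors $v$ of $u$, of $\mathbb E|R_{j-1}(v)|-\mathbb E|R_{j-1}(v)\cap U_s|$.

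Put $\rho_j(u)=\mathbb E|R_j(u)|/W_j$. Since $U_s\subseteq R_j(u)$,

$$
\rho_j(u)\ge\frac1{d(u)}\sum_{v\sim u}\bigl(\rho_{j-1}(v)-\sigma_j(u,v)\bigr).
$$

The two ends of a uniform arc have the same distribution. Writing bars for averages over a uniform arc, we get $\bar\sigma_j\ge\bar\rho_{j-1}-\bar\rho_j$.

Now $\bar\rho_0=1$ and $\bar\rho_r\le|V(X)|/W_r\le1/2$. Hence some $\bar\sigma_j$ is at least $1/(2r)=4\varepsilon$. The claim follows because scores are at most $1$. ∎

A *trial at depth $j$* draws all the samples $B_i(x)$ and marks each vertex independently with probability $1/W_{j-1}$. For all $x$ and $i\le j$, it computes the set $\Lambda_i(x)$ of marked vertices in $R_i(x)$, using $\Lambda_i(x)=\bigcup_{y\in B_i(x)}\Lambda_{i-1}(y)$. For each arc it then computes

$$
Z(u,v)=|\Lambda_j(u)\cap\Lambda_{j-1}(v)|.
$$

The *test* estimates each score by the median of $\Theta(\gamma)$ means, each taken over $64/\varepsilon^2$ independent trials. It *accepts* an arc, and its edge, at depth $j$ if the estimate is at least $3\varepsilon/2$.

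**Lemma 4.** Suppose $W_r\ge2|V(X)|$. Except with negligible probability:

- every arc accepted at depth $j$ has $\sigma_j\ge\varepsilon$;
- at least a $2\varepsilon$ fraction of the edges are accepted at some depth;
- every trial at depth $j$ has $|\Lambda_i(x)|\le2\gamma$ for $i<j$, and $|\Lambda_j(x)|\le2\gamma D_j$;
- the test takes $\tilde O(|E(X)|)$ time.

*Proof.* Given the layers, $Z(u,v)$ is binomial with mean at most $1$. Thus $\mathbb EZ=\sigma_j$ and $\mathbb EZ^2\le2$. By Chebyshev's inequality, each mean is within $\varepsilon/2$ of the score with probability at least $7/8$. The median is that accurate with probability at least $1-e^{-\gamma}$. With Lemma 3, this proves the first two claims.

For $i<j$, given the layers, $|\Lambda_i(x)|$ is also binomial with mean at most $1$. So (1) gives $|\Lambda_i(x)|\le2\gamma$, and the bound on $\Lambda_j(x)$ follows from the recursion.

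Computing the sets therefore costs $\tilde O(D|V(X)|)$ per trial. This is $\tilde O(|E(X)|)$ by the minimum degree. Each $Z(u,v)$ takes at most $2\gamma$ lookups, and there are $O(r^3\gamma)$ trials. ∎

## 4. Keeping high-score edges spanned under deletions

A *cell* is built on a profile, a graph $X$ of minimum degree at least $K$, and a set of *certified* edges of $X$. Each certified edge must have an orientation $(u,v)$ and a depth $j$ such that

$$
\sigma_j(u,v)\ge\varepsilon\qquad\text{and}\qquad D_j=\Delta. \tag{3}
$$

The adversary deletes edges of $X$ one at a time. Let $F$ be the set deleted so far. **Degrees, neighbors, scores and random walks always refer to the original graph $X$.**

The cell may *release* certified edges, after which it is no longer responsible for them. A certified edge is *active* if it is neither deleted nor released.

**State.** A *batch* of $x$ consists of $L\Delta$ independent uniform neighbors of $x$. Each vertex keeps a queue of $D/\Delta$ batches. The output $H_X$ consists of the edges $xy\notin F$ such that $y$ occurs in the queue of $x$.

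**Deletion.** Add the edge to $F$. From each endpoint, run a fresh random walk of $r-1$ steps. Every vertex $x$ on these walks, including the starting vertices, is *touched* once. A touch does two things:

1. It drops the oldest batch of $x$ and appends a fresh one.
2. It releases $L\Delta$ arbitrary active edges incident with $x$, or all of them if fewer remain.

The output has at most $K|V(X)|$ edges. Initialization takes $\tilde O(|E(X)|)$ time. With a multiplicity counter on each edge, a deletion takes $\tilde O(\Delta)$ time. It releases at most $2rL\Delta$ edges.

**Proposition 5.** Except with negligible probability, at all times the endpoints of every active edge are at distance at most $2r-1$ in $H_X$.

For the proof, draw all batches in advance in a table with one row per vertex. Each row has $D/\Delta+|E(X)|\le2n^2$ batches, which are revealed in order as they are needed.

A *layer-$a$ window* consists of $D_a/\Delta$ consecutive batches in a row. Cut its $LD_a$ samples, in order, into $L$ *blocks* of $D_a$ samples. The *current* layer-$a$ window of $x$ consists of the newest $D_a/\Delta$ batches in its queue.

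### 4.1 Overlap survives every splice

Define

$$
\Phi_{a,b}(S,T)=\mathbb E\,|R_a(S)\cap R_b(T)|.
$$

The expectation is over the layers of §3. Thus $\Phi$ is a fixed function, independent of the table and the deletions.

**Lemma 6.** Except with negligible probability, the table has the following property. Let $1\le a\le r$ and $0\le b\le a$, and let $S,T$ be disjoint vertex sets. Choose any layer-$a$ window in each row $x\in S$, and let $S_\ell$ be the union of their $\ell$-th blocks. Then

$$
\frac1L\sum_{\ell=1}^L\Phi_{a-1,b}(S_\ell,T)\ \ge\ (1-\varepsilon)\Phi_{a,b}(S,T)-\frac\eta2W_{a-1}(|S|+|T|).
$$

*Proof.* The case $S=\emptyset$ is trivial. Otherwise fix all the choices, and put $s=|S|+|T|$ and $Z=\sum_\ell\Phi_{a-1,b}(S_\ell,T)$.

Each $S_\ell$ is distributed as $\bigcup_{x\in S}B_a(x)$. Since $b\le a$ and $S\cap T=\emptyset$, the samples $B_a(x)$ for $x\in S$ are independent of all samples determining $R_{a-1}(\cdot)$ and $R_b(T)$. Hence $\mathbb EZ=L\Phi_{a,b}(S,T)$.

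Let $Z_p$ be the value of $Z$ when the $p$-th sample of the chosen windows is omitted. Then $0\le Z-Z_p\le W_{a-1}$.

Expand $\Phi$ over outcomes of the layers and over vertices $z\in R_b(T)$. This writes $Z$ as a nonnegative combination of indicators of the form "some sample $y$ in an $\ell$-th block has $z\in R_{a-1}(y)$". Each indicator is switched off by at most one single omission. Therefore $\sum_p(Z-Z_p)\le Z$.

Apply (2) with $g=\gamma s$. Since $\gamma/(2\varepsilon L)\le\eta/2$, the claimed inequality fails with probability at most $e^{-\gamma s}$. There are at most $(r+1)^2\bigl(n^2(2n^2+1)\bigr)^s$ choices with a given $s$. Summing over $s\ge1$ gives a negligible probability. ∎

### 4.2 Deletions do little damage

Define $h_0(x)=0$ and, for $1\le a\le r$,

$$
c_a(x,y)=\mathbf 1[xy\in F]+h_{a-1}(y),\qquad h_a(x)=\frac1{d(x)}\sum_{y\sim x}c_a(x,y).
$$

So $h_a(x)$ is the expected number of deleted edges traversed by an $a$-step walk from $x$, and $0\le c_a\le r$. These quantities only increase over time. A superscript $t$ denotes the value after $t$ deletions.

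**Lemma 7.** Except with negligible probability, the following hold at all times.

(i) If $x$ is incident with an active edge, then $h_r(x)\le\eta/\Delta$.

(ii) For all $x$ and $a$, the average of $c_a(x,y)$ over the samples $y$ in the current layer-$a$ window of $x$ is at most $(1+\varepsilon)h_a(x)+\eta/\Delta$.

*Proof.* Let $P$ be the random-walk matrix of $X$. By reversibility, deleting $zz'$ increases $d(x)h_a(x)$ by

$$
d(x)\sum_{i=0}^{a-1}\left(\frac{P^i(x,z)}{d(z)}+\frac{P^i(x,z')}{d(z')}\right)=\sum_{i=0}^{a-1}\bigl(P^i(z,x)+P^i(z',x)\bigr).
$$

This is at most the expected number of occurrences of $x$ on the two walks. That number is at most $2rp_t$, where $p_t$ is the probability that deletion $t$ touches $x$, given the past and the deleted edge.

Let $I_t$ indicate this touch. The conditional expectation of $e^{-I_t}$ is at most $e^{-p_t/2}$. Thus, for fixed $s$, the process $\exp\sum_{s<t'\le t}(p_{t'}/2-I_{t'})$ is a supermartingale in $t$. Markov's inequality and a union bound give, except with negligible probability,

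$$
d(x)\bigl(h_a^t(x)-h_a^s(x)\bigr)\le4r\bigl(N_x(s,t)+\gamma\bigr) \tag{4}
$$

for all $x$, $a$ and $s\le t$. Here $N_x(s,t)$ counts the touches of $x$ during $(s,t]$.

For (i), every touch of $x$ so far has released $L\Delta$ edges at $x$. Hence $N_x(0,t)\le d(x)/(L\Delta)$. Since $d(x)\ge L\Delta$, inequality (4) gives

$$
h_r(x)\le\frac{4r(1+\gamma)}{L\Delta}\le\frac\eta\Delta.
$$

For (ii), fix a layer-$a$ window in row $x$, and let $q=D_a/\Delta$. Let $s$ be the time at which its first batch is revealed, with $s=0$ for an initial batch. Just before that revelation, $c_a^s$ is determined and the whole window is still fresh. By (1), except with probability $e^{-\gamma}$,

$$
\sum_{y\text{ in the window}}c_a^s(x,y)\le(1+\varepsilon)LD_a\,h_a^s(x)+8r^2\gamma.
$$

Also $LD_a\le d(x)$, so by (1) no neighbor occurs more than $2\gamma$ times in the window. Except with negligible probability, both statements hold for every window that is ever used.

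If the window is current at time $t$, then $N_x(s,t)<q$. By (4),

$$
\sum_{y\sim x}\bigl(c_a^t(x,y)-c_a^s(x,y)\bigr)\le4r(q+\gamma)\le8rq\gamma.
$$

Every term is nonnegative, so the sum over the window has grown by at most $16rq\gamma^2$. Using $r\le\gamma$, that sum is now at most $(1+\varepsilon)LD_ah_a^t(x)+24rq\gamma^2$. Dividing by $LD_a=Lq\Delta$ proves (ii). ∎

### 4.3 Proof of Proposition 5

Assume the conclusions of Lemmas 6 and 7. The rest of the argument is deterministic. Fix a time and an active edge, with $(u,v)$ and $j$ as in (3). Note that $W_j=\Delta W_{j-1}$.

We grow two sets $S,T$, carrying indices $a,b$. Start with $S=\{u\}$, $a=j$, $T=\{v\}$ and $b=j-1$. We maintain three invariants:

- $b\in\{a-1,a\}$;
- $S$ lies within distance $j-a$ of $u$ in $H_X$, and $|S|W_a\le W_j$;
- $T$ lies within distance $j-1-b$ of $v$ in $H_X$, and $|T|W_b\le W_{j-1}$.

If $S$ and $T$ ever meet, then $u$ and $v$ are at distance at most $2j-1$, as required. Suppose they never meet.

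Define a penalty and a potential by

$$
\pi_a(S)=(1+\varepsilon)^aW_a\sum_{x\in S}h_a(x),\qquad
\Psi=(1-\varepsilon)^{a+b}\Phi_{a,b}(S,T)-\pi_a(S)-\pi_b(T).
$$

We have $(1+\varepsilon)^r\le2$, $(1-\varepsilon)^{2r}\ge3/4$ and $h_a\le h_r$. By (3) and Lemma 7(i), initially

$$
\Psi\ge(3\varepsilon/4-4\eta)W_{j-1}.
$$

While $a\ge1$, we *expand* $S$ if $b=a-1$, and expand $T$ if $b=a$. Call the expanded set $U$ and the other set $U'$. In both cases their indices are $a$ and $b$, respectively. The invariants and $D_a\ge\Delta$ give

$$
W_{a-1}(|S|+|T|)\le2W_{j-1},\qquad W_a|U|\le\Delta W_{j-1}. \tag{5}
$$

Take the current layer-$a$ windows of the vertices in $U$. Let $U_\ell$ be the union of their $\ell$-th blocks. Let $U_\ell^*\subseteq U_\ell$ be the union formed using only samples whose edge is not deleted. Replacing $U$ by any $U_\ell^*$ and lowering its index by one preserves the invariants. Let $\Psi_\ell$ be the resulting potential.

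Omitting a sample lowers $\Phi_{a-1,b}$ by at most $W_{a-1}$. Each retained sample $y$ adds at most $(1+\varepsilon)^{a-1}W_{a-1}h_{a-1}(y)$ to the penalty. Hence

$$
\begin{aligned}
\Psi_\ell\ \ge\ &(1-\varepsilon)^{a+b-1}\Phi_{a-1,b}(U_\ell,U')-\pi_b(U')\\
&-(1+\varepsilon)^{a-1}W_{a-1}\sum_{x\in U}\ \sum_{y\text{ in block }\ell\text{ of }x}c_a(x,y).
\end{aligned}
$$

Average over $\ell$. By Lemma 6 and (5), the first term averages to at least

$$
(1-\varepsilon)^{a+b}\Phi_{a,b}(U,U')-\eta W_{j-1}.
$$

By Lemma 7(ii) and (5), the last subtracted term averages to at most

$$
(1+\varepsilon)^{a-1}W_a\sum_{x\in U}\Bigl((1+\varepsilon)h_a(x)+\frac\eta\Delta\Bigr)\le\pi_a(U)+2\eta W_{j-1}.
$$

So some $\ell$ has $\Psi_\ell\ge\Psi-3\eta W_{j-1}$. We use that $\ell$ for the expansion.

After $2j-1$ expansions we have $a=b=0$, and

$$
|S\cap T|=\Psi\ge\Bigl(\frac{3\varepsilon}4-7r\eta\Bigr)W_{j-1}=\Bigl(\frac3{32}-\frac7{100}\Bigr)\frac{W_{j-1}}r>0.
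$$

This contradicts the assumption that the sets never meet. ∎

## 5. Covering all edges

A *piece* is a data structure on a set $E_0$ of edges of $G$ with the following properties.

- It is built in $\tilde O(|E_0|+1)$ time.
- It handles each deletion in $\tilde O(\Delta)$ worst-case time, releasing $\tilde O(\Delta)$ edges.
- It outputs $\tilde O(n^{1+1/k})$ undeleted edges of $E_0$.
- Except with negligible probability, at all times every edge of $E_0$ that is neither deleted nor released has its endpoints within distance $2r-1$ in the output.

The constructions below meet their resource bounds except with negligible probability. All these bounds can be checked during construction. If one is exceeded, we abort and use a piece that does nothing. The first three properties therefore always hold.

**The covering routine.** The input is a graph $X_0$ and a profile with $W_r\ge2|V(X_0)|$. Repeat the following round.

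1. While some vertex has degree below $K$, remove it and *keep* its remaining edges. Kept edges stay in the output until they are deleted. Stop if no vertices remain.
2. Run the test on the remaining graph $X$.
3. Build a cell on $X$, certifying the edges accepted at some depth $j$ with $D_j=\Delta$. Call the other accepted edges *deferred*.
4. Remove all accepted edges from the working graph. The cell retains its own copy of $X$.

By Lemma 4, condition (3) holds in every cell and there are $O(r\log n)$ rounds. The total time is $\tilde O(|E(X_0)|)$, ignoring isolated vertices.

Each edge is kept, certified in one cell, or deferred. At most $K|V(X_0)|$ edges are kept, so the total output has $\tilde O(D|V(X_0)|)$ edges. A deletion is passed to every cell whose graph contains the edge.

### 5.1 Pieces for Theorem 1

Take $r=k$ and $D_1=\dots=D_r=\Delta=\lceil(2n)^{1/k}\rceil$. Run the routine on $E_0$. No edge is deferred, so Proposition 5 shows that the result is a piece with stretch $2k-1$.

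### 5.2 Pieces for Theorem 2

If $\delta>1/(3k)$, Theorem 2 follows from Theorem 1 with parameter $3k$. So assume $\delta\le1/(3k)$, and put

$$
\kappa=6k,\qquad r=\lceil\kappa\ln(3/\delta)\rceil+1.
$$

Let the integer $\tau=O(r^4\gamma\log n)$ bound the number of trials in one call of the routine. This bound does not depend on $\Delta$. Put

$$
Q=\max\{96r\gamma,\,16\gamma\tau\},\qquad \Delta=\max\{\lceil n^\delta\rceil,\,2Q^2\}=\tilde O(n^\delta).
$$

We recurse on the deferred edges. A *node* of the recursion is a graph with $m$ edges and $N_0$ vertices, none of them isolated. The root has edge set $E_0$. Each node is processed in three steps.

**Step 1: split vertices.** Let $d^*=\lceil2m/N_0\rceil$. Replace each vertex $x$ by $\lceil d(x)/d^*\rceil$ copies, each receiving between $1$ and $d^*$ of its edges. The new graph has $N\le2N_0$ vertices. Moreover, $N\le2m\le n^2$ and $d^*\le8m/N$.

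Edges keep their identities. A path in the split graph projects to a walk of the same length in $G$.

**Step 2: run the routine.** Define the profile inductively by

$$
\theta_j=\frac{2N}{W_{j-1}},\qquad D_j=\Delta\left\lceil\frac{\theta_j^{1/\kappa}}{\Delta}\right\rceil.
$$

Then $\theta_1\le n^3$ and $\theta_{j+1}\le\theta_j^{1-1/\kappa}$. Hence $\theta_r\le n^\delta\le D_r$, which gives $W_r\ge2N$ as required. Also

$$
D\le\Delta+(2n^2)^{1/\kappa}=\tilde O(n^{2/\kappa}).
$$

**Step 3: form children.** A deferred edge has an arc $(u,v)$ accepted at a depth $j$ with $D_j>\Delta$. For such a depth,

$$
\theta_j^{1/\kappa}>\Delta\qquad\text{and}\qquad D_j\le2\theta_j^{1/\kappa}. \tag{6}
$$

The arc's estimated score is positive, so some trial at depth $j$ has a vertex $z\in\Lambda_j(u)\cap\Lambda_{j-1}(v)$. Assign the edge to one such pair (trial, $z$). The edges assigned to the same pair, with their endpoints, form a child node.

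**Lemma 8.** Except with negligible probability, the children from any one trial at depth $j$ have at most $16\gamma\theta_j^{1/\kappa}N_0$ vertices in total. Each has at most $Qm/\theta_j$ edges.

*Proof.* By Lemma 4, a vertex $x$ belongs to at most $|\Lambda_j(x)|+|\Lambda_{j-1}(x)|\le4\gamma D_j$ of these children. The first claim follows from (6) and $N\le2N_0$.

For the second claim, fix $z$ and let $A_i=\{x:z\in R_i(x)\}$. Write $\operatorname{vol}$ for the sum of degrees in the graph on which the trial was run. The child of $z$ has at most $\operatorname{vol}(A_{j-1})$ edges. We have

$$
\operatorname{vol}(A_i)\le\sum_x\sum_{y\in B_i(x)}d(x)\,\mathbf 1[y\in A_{i-1}].
$$

Given the lower layers, the right side is a sum of independent terms in $[0,d^*]$, with mean $D_i\operatorname{vol}(A_{i-1})$. By (1) with $\lambda=1/r$, except with negligible probability,

$$
\operatorname{vol}(A_i)\le(1+1/r)D_i\operatorname{vol}(A_{i-1})+r\gamma d^*.
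$$

Divide by $W_i$ and iterate, using $\operatorname{vol}(A_0)\le d^*$ and $W_i\ge2^i$. This gives

$$
\operatorname{vol}(A_{j-1})\le e(1+r\gamma)d^*W_{j-1}\le6r\gamma\cdot\frac{8m}N\cdot\frac{2N}{\theta_j}\le\frac{Qm}{\theta_j}.\qquad\blacksquare
$$

**Time.** By (6), each child has at most $Qm/\Delta\le m/2$ edges. The recursion thus has depth $O(\log n)$. Children are edge-disjoint, so construction takes $\tilde O(|E_0|)$ time. Each edge lies in $O(r\log^2n)$ cells, so a deletion costs $\tilde O(\Delta)$ time and releases $\tilde O(\Delta)$ edges.

**Size.** Give a node the weight $N_0m^{2/\kappa}$. By Lemma 8 and (6), the children from one trial have total weight at most

$$
16\gamma\theta_j^{1/\kappa}N_0\left(\frac{Qm}{\theta_j}\right)^{2/\kappa}\le\frac{16\gamma Q}{\Delta}\,N_0m^{2/\kappa}.
$$

Summing over at most $\tau$ trials, the children weigh at most $Q^2/\Delta\le1/2$ times their parent. The root weighs at most $n^{1+4/\kappa}$. Hence the sum of $N_0$ over all nodes is at most $2n^{1+4/\kappa}$. Each node outputs $\tilde O(n^{2/\kappa}N_0)$ edges, for a total of $\tilde O(n^{1+6/\kappa})=\tilde O(n^{1+1/k})$.

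**Stretch.** Every edge is eventually kept or certified in one cell. Cells consist of edges of $E_0$, so the stretch does not accumulate through the recursion. Proposition 5 and a union bound over the polynomially many cells give stretch $2r-1=O(k\log(1/\delta))$.

## 6. The fully dynamic algorithm

We now combine pieces by temporal aggregation. Treat every insertion as creating a new edge, and record on each edge the time at which it is deleted. Step $t$ is the processing of update $t$.

During preprocessing, build a piece on the initial graph. It stays in service permanently.

**The log.** At step $t$, we log:

- the inserted edge, if there is one;
- all edges released by any piece during this step;
- the edge, if present, on the next vertex pair in a fixed cyclic order of all pairs.

**The landmarks.** For each level $0\le i\le\lceil2\log_2n\rceil$ and each positive multiple $s$ of $2^i$, there is a piece $\mathcal P(i,s)$. Its input consists of the edges logged during $(s-2^i,s]$ that are present after step $s$. It follows this schedule.

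| Steps | Activity |
|---|---|
| $(s,\ s+2^i]$ | Collect the input and build the piece, spreading the work evenly. |
| $(s+2^i,\ s+2\cdot2^i]$ | Replay the updates after $s$, two per step, until caught up. |
| $(s+2\cdot2^i,\ s+6\cdot2^i]$ | Be *in service*, processing each update as it arrives. |
| $(s+6\cdot2^i,\ s+7\cdot2^i]$ | Dismantle the piece, spreading the work evenly. |

A piece ignores all updates except deletions of its own input edges.

**The spanner.** The graph $H$ consists of the present edges that are in the output of an existing piece or were logged in the last three steps. We maintain it with a reference counter on each edge. A deleted edge leaves $H$ at once, regardless of its counter.

**Time and size.** At most seven pieces per level exist at any time, and each processes at most two deletions per step. Releases are caused only by deletions from $G$, and never by other releases. So $\tilde O(\Delta)$ edges are logged per step, whatever the sizes of the pieces.

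A level-$i$ piece therefore has $\tilde O(2^i\Delta)$ input edges. Building or dismantling it costs $\tilde O(\Delta)$ per step. The worst-case update time is $\tilde O(\Delta)$, and $H$ has $\tilde O(n^{1+1/k})$ edges.

**Stretch.** A piece's input is fixed before it draws any randomness. Each deletion is chosen before the piece draws the randomness used to process it. Thus the guarantee of §5 applies, with the rest of the algorithm regarded as part of the adversary. Fix a step $t$. Except with negligible probability, all $O(\log n)$ pieces in service at step $t$ satisfy their guarantees.

Let $e$ be an edge present after step $t$. If $e$ has never been logged, it is an initial edge that the initial piece has not released. That piece spans it.

Otherwise, let $t_e$ be the last step at which $e$ was logged. The cyclic scan ensures that $t-t_e<n^2$. If $t-t_e\le2$, then $e\in H$. If not, choose $i$ with

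$$
3\cdot2^i\le t-t_e<6\cdot2^i,
$$

and let $s$ be the least multiple of $2^i$ with $s\ge t_e$. Then $e$ belongs to the input of $\mathcal P(i,s)$. This piece is in service, because $2\cdot2^i<t-s<6\cdot2^i$. It has not released $e$, since that would have logged $e$ after $t_e$. Its output therefore contains a path of at most $2r-1$ present edges between the endpoints of $e$.

So $H$ is a $(2r-1)$-spanner. The pieces of §5.1 give Theorem 1, and those of §5.2 give Theorem 2. ∎

**Weighted graphs.** For weights in $[1,w]$ and $0<\xi\le1$, run one copy of the algorithm on each weight class $[(1+\xi)^i,(1+\xi)^{i+1})$. This multiplies the stretch by $1+\xi$ and the size by $O(1+\xi^{-1}\log w)$. Each update affects only one copy.
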